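\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Imag}{\operatorname{Im}}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{THEOREM}{Theorem}
\newtheorem{LEMMA}[THEOREM]{Lemma}
\newtheorem{PROPOSITION}[THEOREM]{Proposition}

\begin{document}

\begin{center}
\Large{\textbf{On the exact fractal dimension of the eigenvectors of the rational Calogero--Moser Lax matrix with random momenta}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

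\begin{abstract}
With equidistant positions and independent random momenta, the Lax matrix of the rational Calogero--Moser system is an Anderson model with the critical hopping $\ri g/(j-l)$. We determine the fractal dimension of its eigenvectors exactly, at every coupling and for every sufficiently regular law of the momenta. At energy $E$ it equals $1-(1-2\pi g\rho(E))^2$, where $\rho$ is the density of states. The same number is almost surely the local dimension of the spectral measures of the infinite matrix. We also transfer the formula to the local density of states of the $BC_N$-type Lax matrix.
\end{abstract}

\section{Introduction}

The Lax matrices of the Calogero--Moser and the Ruijsenaars--Schneider--van Diejen (RSvD) systems have a second life in random matrix theory. Bogomolny, Giraud and Schmit \cite{BGS1,BGS2} chose the momenta at random. They found spectra lying between the Poisson and the Wigner--Dyson statistics, and eigenvectors that look multifractal in simulations (see also \cite{FG}). In his work on the rational $BC_n$ RSvD system, Pusztai \cite{Pusztai} lists these ensembles among the applications that motivate the study of Lax matrices, and he notes that they had been considered in type $A$ only. Their interest comes from the decay of the matrix entries like $|j-l|^{-1}$. At this rate a disordered chain is expected to behave like a system at the Anderson transition \cite{Levitov,EM}, whose eigenvectors are neither localized nor extended.

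The basic characteristic of such an eigenvector is its information dimension: the exponent $D$ for which it effectively occupies $N^D$ out of $N$ sites. For the Lax ensembles, Bogomolny and Giraud \cite{BG2,BG3} computed the fractal dimensions perturbatively near $D=0$ and $D=1$, and numerically in between. They also conjectured \cite{BG1} that $1-D$ is the level compressibility; see \cite{Jiricek} for recent numerical tests. For the unitary Ruijsenaars--Schneider ensemble with coupling $0<a<1$ this predicts $D=1-(1-a)^2$. On the rigorous side, hopping that decays with a higher power gives localization at strong disorder \cite{AM}, and power-law band matrices are studied in \cite{FYY}. Exact fractal exponents are known for decaying random potentials \cite{KLS} and for point scatterers \cite{KU}. We are not aware of a published exact formula for a non-trivial fractal dimension of an Anderson model with independent identically distributed potential. In this paper we prove such a formula.

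Let $g>0$, and let $V_j$ $(j\in\bZ)$ be independent real random variables with a common bounded density $f$. We assume that, for some $\alpha>1$,
\begin{equation}\label{hyp}
\int\bigl(\sqrt{f(t+s)}-\sqrt{f(t)}\bigr)^2\dd t\le C|s|^\alpha\qquad(s\in\mathbb R).
\end{equation}
Finite Fisher information suffices, so the Gaussian and Cauchy laws are included. The uniform law is not. We consider the self-adjoint operator $H$ on $\ell^2(\bZ)$ with entries
\begin{equation}\label{H}
H_{jj}=V_j,\qquad H_{jl}=\frac{\ri g}{j-l}\quad(j\ne l).
\end{equation}
Its off-diagonal part is bounded, with spectral distribution uniform on $[-\pi g,\pi g]$. The restriction $H_S$ to a finite set $S$ is Moser's Lax matrix \cite{Moser} with positions $j\in S$ and momenta $V_j$. For Gaussian $f$ this is the rational Calogero--Moser ensemble of \cite{BG2}. Put $m(z)=\bE\,(H-z)^{-1}_{00}$. Averaging over $V_0$ gives $|\Imag m|\le\pi\|f\|_\infty$, so the density of states $\rho(E)=\pi^{-1}\Imag m(E+\ri0)$ exists for almost every $E$ and is at most $\|f\|_\infty$. Our main result is that the dimension at energy $E$ is
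\begin{equation}\label{D}
D(E)=1-\bigl(1-\nu(E)\bigr)^2,\qquad\text{where}\quad\nu(E)=2\pi g\rho(E)\in[0,1].
\end{equation}
Thus the disorder enters only through the density of states. For Cauchy disorder of width $\gamma$, Lloyd's argument \cite{Lloyd} gives
\[
\nu(E)=\frac1\pi\Bigl(\arctan\frac{E+\pi g}{\gamma}-\arctan\frac{E-\pi g}{\gamma}\Bigr),
\]
so in that case $D$ is an elementary function with values in $(0,1)$.

The paper is organized as follows. Section \ref{S2} collects the consequences of the moment map constraint and two analytic estimates. In particular, the components of the eigenvectors are expressed through a ratio of two determinants, the Baker function. Section \ref{S3} is the technical core. There we compute the mean of the logarithm of this ratio and prove a law of large numbers for it. In Section \ref{S4} we derive the two main theorems. Theorem \ref{T1} identifies $D(E)$ as the dimension of typical eigenvectors of the finite matrices. Theorem \ref{T2} identifies it as the almost sure local dimension of the spectral measures of $H$. Section \ref{S5} treats the $BC_N$-type matrix, and Section \ref{S6} lists what remains open.

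\section{Preliminaries}\label{S2}

Throughout, $I$ is a fixed bounded interval of energies. Constants $C$ may depend on the couplings, on $f$ and on $I$. The integer $N$ is large, and $n=\log N$. Inner products are antilinear in the first argument. We write $\|\cdot\|_1$ and $\|\cdot\|_2$ for the trace and Hilbert--Schmidt norms, and $e$ for the vector with all entries equal to one.

\subsection{Consequences of the moment map constraint}

Take distinct real numbers $q_l$ and complex numbers $p_l$. Let $K$ be the matrix with diagonal entries $p_l$ and off-diagonal entries $\ri g/(q_j-q_l)$, and let $Q=\diag(q_l)$. Then
\begin{equation}\label{mom}
QK-KQ=\ri g(ee^*-\one),
\end{equation}
which is the constraint of Kazhdan, Kostant and Sternberg \cite{KKS}. With $\Imag A=(A-A^*)/2\ri$, it implies
\begin{equation}\label{pos}
\Imag(QK)=\frac g2(ee^*-\one)+\diag(q_l\Imag p_l).
\end{equation}
Hence $K$ is invertible as soon as $q_l\Imag p_l\ge g$ for all $l$. The next formula goes back to Sawada and Kotera \cite{SK}.

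\begin{LEMMA}\label{Lmatch}
Summing over all collections $\mathcal P$ of disjoint pairs of indices, we have
\[
\det K=\sum_{\mathcal P}\ \prod_{\{j,l\}\in\mathcal P}\frac{-g^2}{(q_j-q_l)^2}\prod_{l\text{ unpaired}}p_l .
\]
\end{LEMMA}

\begin{proof}
We must show that the cycles on a given set of at least three indices cancel in the expansion of the determinant. Each of them arises from a cycle $\tau$ on all indices but one, say $r$, by inserting $r$ between some $j$ and $\tau(j)$. This multiplies the weight by a fixed constant times $(q_j-q_r)^{-1}+(q_r-q_{\tau(j)})^{-1}$. The sum of these factors over $j$ is zero.
\end{proof}

Now let $S\subset\bZ\setminus\{0\}$ be finite, and let $E$ be real and outside the spectrum of $H_S$. Put $K=H_S-E$ and $X=\diag(l)_{l\in S}$, and define
\begin{gather*}
h=\ri gX^{-1}e,\qquad u=K^{-1}h,\qquad a=K^{-1}e,\\
\sigma=\ip eu,\qquad\psi=1-\sigma,\qquad F_S(E)=\log|\psi|^2.
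\end{gather*}
The vector $h$ couples the site $0$ to $S$. The number $\psi$ is, up to conventions, a value of Wilson's Baker function \cite{Wilson}. We attach the subscript $S$ to these objects when necessary.

\begin{LEMMA}\label{Lbaker}
We have
\begin{gather}
|\psi|^2=1+\|u\|^2=1+g^2\|X^{-1}a\|^2=\Bigl|\frac{\det(K+\ri gX^{-1})}{\det K}\Bigr|^2,\label{norm}\\
Xu=\ri gK^{-1}(\psi e+u),\qquad X^{-1}a=K^{-1}(\bar\psi X^{-1}e-\ri gX^{-2}a).\label{shift}
\end{gather}
\end{LEMMA}

\begin{proof}
Evaluate \eqref{mom} on $u$, using $Ku=h$ and $Xh=\ri ge$. This gives $\sigma+\bar\sigma=|\sigma|^2-\|u\|^2$, which is the first equality. The constraint can also be written as
\begin{equation}\label{mom2}
X^{-1}K-KX^{-1}=-\ri gX^{-1}(ee^*-\one)X^{-1}.
\end{equation}
Put $y=\ip e{X^{-1}a}$, so that $\bar\psi=1+\ri gy$. Evaluating \eqref{mom2} on $a$ gives $2\Imag y=g(|y|^2-\|X^{-1}a\|^2)$, which is the second equality. Next,
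\[
\psi=\frac{\det(XK-\ri gee^*)}{\det(XK)}=\frac{\det(KX-\ri g)}{\det(XK)},
\]
and the third equality follows by taking adjoints. Applying \eqref{mom} to $u$ and \eqref{mom2} to $a$ yields \eqref{shift}.
\end{proof}

\begin{LEMMA}\label{Leigen}
Let $\lambda_k$ and $\varphi_k$ be the eigenvalues and normalized eigenvectors of $H_{\{1,\dots,N\}}$. For all $j$ and $k$,
\begin{equation}\label{lower}
|\varphi_k(j)|^{-2}\le1+N^2\bigl(4+|V_j-\lambda_k|/g\bigr)^2.
\end{equation}
Relabel the sites by a translation that takes $j$ to $0$, and let $S$ be the set of the other sites. Then for every Borel function $\Phi\ge0$, the average over $V_j$ satisfies
\begin{equation}\label{avg}
\bE_{V_j}\sum_k|\varphi_k(j)|^2\,\Phi\bigl(\lambda_k,|\varphi_k(j)|^2\bigr)\le\|f\|_\infty\int\Phi\bigl(E,\mathrm e^{-F_S(E)}\bigr)\dd E.
\end{equation}
\end{LEMMA}

\begin{proof}
Let $(\varphi_0,\varphi)\in\mathbb C\oplus\ell^2(S)$ be a normalized eigenvector with eigenvalue $E$, and let $K=H_S-E$. Then $K\varphi=-\varphi_0h$ and $(V_j-E)\varphi_0=-\ip h\varphi$. Put $x=\|X^{-1}\varphi\|$. Evaluating \eqref{mom2} on $\varphi$ and using $\|h\|\le2g$, we get
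\[
x^2\le g^{-2}|V_j-E|^2|\varphi_0|^2+4x|\varphi_0|.
\]
Hence $x\le(4+|V_j-E|/g)|\varphi_0|$. Since $N^2x^2\ge1-|\varphi_0|^2$, this proves \eqref{lower}.

In particular $\varphi_0\neq0$, so $h$ lies in the range of $K$. A null vector of $K$ would therefore be orthogonal to $h$ and would extend to an eigenvector vanishing at $j$, which is impossible. So the eigenvalues are the solutions of $V_j=v(E)$, where $v(E)=E+\ip h{K^{-1}h}$, and $|\varphi_0|^{-2}=1+\|u\|^2=v'(E)$. The change of variables $V_j=v(E)$ on each interval of monotonicity gives \eqref{avg}. This last step is the usual spectral averaging \cite{SW}.
\end{proof}

\subsection{Analytic background}

The first estimate is a finite-dimensional form of a known weak-type bound, see \cite{AENSS}.

\begin{LEMMA}\label{Lweak}
For every Hermitian matrix $A$ and all matrices $Y,Z$ of compatible sizes,
\[
\int_I\|Y^*(A-E)^{-1}Z\|_2^{1/2}\,\dd E\le C\,\|Y\|_2^{1/2}\|Z\|_2^{1/2}.
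\]
\end{LEMMA}

\begin{proof}
By Boole's identity, the set where $|\ip y{(A-E)^{-1}y}|>t$ has measure $2\|y\|^2/t$. By polarization this proves the claim when $Y$ and $Z$ are vectors. In general, apply this case to $Y\xi$ and $Z\xi'$ with independent standard Gaussian vectors $\xi,\xi'$. Then use that $\bE|\ip\xi{T\xi'}|^{1/2}\ge c\|T\|_2^{1/2}$ for every matrix $T$, with an absolute constant $c>0$.
\end{proof}

Suppose that $S\subset\{R\le|l|\le L\}$. Then $\|\one_S\|_2^2\le2L$ and $\|h\|^2\le C/R$. By \eqref{norm} and Lemma \ref{Lweak}, for \emph{all} real values of the $V_l$,
\begin{equation}\label{crude}
0\le F_S\le\log(L/R)+\Theta,\qquad\text{where}\quad\int_I\Theta^2\,\dd E\le C.
\end{equation}

The second estimate says that an interval communicates with its exterior through few channels.

\begin{LEMMA}\label{Lrank}
Let $M\ge2$, and let $B$ consist of at most $M$ consecutive points of a translate of $\bZ$. Let $B'$ be a $1$-separated set of real numbers at distance at least $1$ from the convex hull of $B$. Put $W=(\ri g/(q-q'))_{q\in B',\,q'\in B}$ and $d=\diag(\operatorname{dist}(q,B))_{q\in B'}$.

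(i) We have $\|W\|_1\le C\log M$.

(ii) Let $K$ be an invertible operator on $\ell^2(B\cup B')$ with off-diagonal blocks $W,W^*$ and invertible diagonal blocks $K_B,K_{B'}$. Suppose that $K_B^{-1}$ and the block $(K^{-1})_B$ have norm at most $2/\eta$, and that $\|d^{-1}K_{B'}^{-1}d^{-1}\|\le A$. Then
\[
\sum_{l\in B}\bigl|(K^{-1})_{ll}-(K_B^{-1})_{ll}\bigr|\le C\bigl(\eta^{-1}\log^2M+A\eta^{-2}M^{-10}\bigr).
\]
\end{LEMMA}

\begin{proof}
Cut $B$ dyadically from both ends into $O(\log M)$ intervals, each of diameter at most its distance from $B'$. On such an interval, with midpoint $c$, expand
\[
\frac1{q-q'}=\sum_{r\ge0}\frac{(q'-c)^r}{(q-c)^{r+1}},\qquad\Bigl|\frac{q'-c}{q-c}\Bigr|\le\frac13 .
\]
The $r$-th term has rank at most one and norm $O(3^{-r})$. This proves (i).

Truncating the series at $r<p$ leaves entries bounded by $3^{2-p}M^2d(q)^{-3}$. For $p$ a large multiple of $\log M$ we obtain $W=W_1+W_2$ with $\operatorname{rank}W_1\le C\log^2M$ and $\|dW_2\|\le M^{-6}$. By Schur's formula,
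\[
(K^{-1})_B-K_B^{-1}=K_B^{-1}W^*K_{B'}^{-1}W(K^{-1})_B .
\]
The left side has norm at most $4/\eta$. The right side is a matrix of rank $O(\log^2M)$ plus one of norm at most $4A\eta^{-2}M^{-12}$. This bounds the trace norm, and with it the sum in (ii).
\end{proof}

If $K+E\pm\ri\eta$ is self-adjoint for a real $E$, the hypotheses of (ii) hold with $A=1/\eta$.

\section{Growth of the Baker function}\label{S3}

Fix $\beta\in(1/\alpha,1)$. For a parameter $0<\delta\le1$ put
\[
\eta_l=\delta\,2^{-\beta k}\quad\text{if }2^k\le|l|<2^{k+1},\qquad\nu_l=2g\Imag m(E+\ri\eta_l).
\]
The two inequalities on $\beta$ have different roles. Shifting each $V_l$ by $\eta_l$ hardly changes the law of the sequence, because $\beta>1/\alpha$. On the other hand, $\eta_l$ is much larger than the level spacing $1/|l|$ at that distance, because $\beta<1$. Let $S_\pm$ denote the positive and the negative part of $S$, and define
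\begin{equation}\label{M}
\cM(S)=\sum_{l\in S}\frac{\nu_l}{|l|}-\sum_{j\in S_+}\sum_{l\in S_-}\frac{\nu_j\nu_l}{(j-l)^2}.
\end{equation}
We shall show that $F_S$ is close to $\cM(S)$. The two sums produce the two terms of $D=2\nu-\nu^2$.

\subsection{Computing the mean}

In this subsection $S_+$ and $-S_-$ are intervals of integers, possibly empty, contained in $[R,L]$, where $1\le R\le L$. With $\eta=\diag(\eta_l)$, put
\[
K^+=H_S-E+\ri\eta,\qquad K^-=H_S-E+\ri\sgn(X)\,(\eta+g|X|^{-1}).
\]
The next lemma combines Lloyd's contour argument \cite{Lloyd} with the stability of a product measure under small shifts \cite{Shepp}.

\begin{LEMMA}\label{Lcauchy}
We have
\[
\int_I\Bigl|\,\bE F_S-2\,\bE\log\Bigl|\frac{\det K^-}{\det K^+}\Bigr|\,\Bigr|\,\dd E\le C\delta^{1/2}\log(2L/R).
\]
\end{LEMMA}

\begin{proof}
Let $\xi_+,\xi_-$ be standard Cauchy variables, independent of each other and of $V$. Put $V^\xi_l=V_l+\xi_\pm\eta_l$ for $l\in S_\pm$. Squared Hellinger distances are subadditive over products, and $\sum_l\eta_l^\alpha\le C\delta^\alpha$. So by \eqref{hyp}, for fixed $\xi$ the Hellinger distance between the laws of $V$ and $V^\xi$ is at most $C\delta^{1/2}(|\xi_+|+|\xi_-|)^{1/2}$. The average of this bound over $\xi$ is $O(\delta^{1/2})$. By the Cauchy--Schwarz inequality and \eqref{crude},
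\[
\int_I|\bE F_S(V)-\bE F_S(V^\xi)|\,\dd E\le C\delta^{1/2}\log(2L/R).
\]

We now average over $\xi$ exactly, using the last expression in \eqref{norm}. If a polynomial $P$ has no zeros in the open upper (lower) half-plane, the Cauchy average of $\log|P|$ is $\log|P(\ri)|$ (respectively $\log|P(-\ri)|$). By \eqref{pos}, the numerator $\det(K+\ri gX^{-1})$ does not vanish when $\Imag\xi_+\ge0\ge\Imag\xi_-$. So its logarithm averages to $\log|\det K^-|$.

For the denominator, first let $\xi_-$ be real and $\Imag\xi_+>0$. A null vector of $K$ must then vanish on $S_+$, and for almost every $\xi_-$ there is no such vector. Hence we may set $\xi_+=\ri$. After that there are no zeros with $\Imag\xi_->0$, and the average is $\log|\det K^+|$.
\end{proof}

\begin{LEMMA}\label{Lmean}
Uniformly in $E$ and $S$, we have $2\,\bE\log|\det K^-/\det K^+|=\cM(S)+O(\delta^{-6})$.
\end{LEMMA}

\begin{proof}
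We move the two halves of $S$ apart. For $s\ge0$ put $q_l=l+s$ on $S_+$ and $q_l=l$ on $S_-$. Consider the matrices with off-diagonal entries $\ri g/(q_j-q_l)$ and diagonal entries $V_l-E+\ri\zeta_l$, where either
\[
\text{(a)}\ \ \zeta_l=\eta_l+y/|l|\ \text{ with }0\le y\le g,\qquad\text{or}\qquad\text{(b)}\ \ \zeta_l=\sgn(l)(\eta_l+g/|l|).
\]
Let $K$ be one of these matrices or a principal submatrix of one, and let $G=K^{-1}$. In case (a) we have $\Imag K\ge\eta$. In case (b), \eqref{pos} gives $\Imag(QK)\ge|Q|\eta$. Therefore
\begin{equation}\label{weighted}
\|(\omega\eta)^{1/2}G\,(\eta/\omega)^{1/2}\|\le1,
\end{equation}
with $\omega=\one$ in case (a) and $\omega=|Q|$ in case (b).

\emph{Step 1: comparison with isolated blocks.} A block of order $k$ is a set $B=\{l\in S_\pm:2^k\le|l|<2^{k+1}\}$. For $l\in B$ put $\gamma_l=(K_B^{-1})_{ll}$. It does not depend on $s$, and it involves only the $V_j$ with $j\in B$. Let
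\[
\epsilon_k=\delta^{-3}(k+1)^22^{\beta k},\qquad m_l=m(E-\ri\sgn(\zeta_l)\eta_l).
\]
We claim that, whenever the index set of $K$ contains $B$,
\begin{equation}\label{local}
\sum_{l\in B}|G_{ll}-\gamma_l|\le C\epsilon_k,\qquad\sum_{l\in B}|\bE\gamma_l-m_l|\le C\epsilon_k,
\end{equation}
and that
\begin{equation}\label{local2}
\bE|\gamma_l|+|m_l|\le C\delta^{-1}(k+1)\qquad(l\in B).
\end{equation}

For the first bound we apply Lemma \ref{Lrank} with $M=2^{k+1}$. On $B$ the weight $\omega$ varies by a factor of at most $2$, so \eqref{weighted} gives the required bounds on $K_B^{-1}$ and $G_B$. Normalize $\omega$ to equal $1$ at a point of $B$. Outside $B$ we then have $\omega^{\pm1}\le CMd$ and $\eta^{-1}\le CMd/\delta$. By \eqref{weighted} for the complement of $B$, we may take $A=CM^2/\delta$. This gives the first bound.

Next, $\gamma_l=1/(V_l-w)$, where $w$ is independent of $V_l$ and $|\Imag w|\ge\eta_l$. The same is true of the Green function whose mean is $m_l$. Integrating over $V_l$ gives \eqref{local2}, and also $\bE|\Imag\gamma_l|\le C$. Hence
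\[
\bE\|K_B^{-1}\|_2^2\le\eta_l^{-1}\sum_{j\in B}\bE|\Imag\gamma_j|\le C2^k/\eta_l .
\]
By the resolvent identity, dropping the terms $y/|l|$ or $g/|l|$ from $\zeta$ changes $K_B^{-1}$ by at most $C/\eta_l$ in expected trace norm. What remains is a resolvent of $H_B$, and Lemma \ref{Lrank} compares it with the resolvent of $H$ at the same point. This proves the second bound in \eqref{local}.

\emph{Step 2: the separate halves.} On a single half, differentiation in $y$ gives
\[
\log\Bigl|\frac{\det K^-_{S_\pm}}{\det K^+_{S_\pm}}\Bigr|=-\int_0^g\sum_{l\in S_\pm}\frac{\Imag G_{ll}}{|l|}\,\dd y,
\]
where $G$ is of type (a) on $S_\pm$. For $S_-$ we have first replaced $K^-_{S_-}$ by its adjoint. By \eqref{local}, the mean of this expression is $\frac12\sum_{l\in S_\pm}\nu_l/|l|+O(\delta^{-3})$.

\emph{Step 3: the interaction of the halves.} Let $K(s)$ be the matrix on all of $S$ with $K(0)=K^+$ or $K(0)=K^-$. As $s\to\infty$, its determinant tends to the product of the determinants of the two halves. By Lemma \ref{Lmatch},
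\[
\frac{\dd}{\dd s}\log\det K(s)=2g^2\sum_{j\in S_+}\sum_{l\in S_-}\frac{G_{jj}\,G^{(j)}_{ll}}{(j-l+s)^3},
\]
where $G^{(j)}$ is the inverse of $K(s)$ with the site $j$ deleted.

Let $j$ run over a block of order $k$, and $l$ over a block of order $k'$. We replace $G_{jj}G^{(j)}_{ll}$ by $\gamma_j\gamma_l$. These two factors are independent, so we may take their means separately and replace them by $m_j$ and $m_l$. By \eqref{local} and \eqref{local2}, the expected error, summed over the two blocks, is at most
\[
C\delta^{-6}(k+1)^2(k'+1)^2\bigl(2^{k+\beta k'}+2^{\beta k+k'}\bigr),
\]
uniformly in $s$. Integration over $s$ supplies the factor $(2^k+2^{k'})^{-2}$. The sum over $k$ and $k'$ then converges, because $\beta<1$. Thus
\[
\bE\log\Bigl|\frac{\det K(0)}{\det K_{S_+}\det K_{S_-}}\Bigr|=-g^2\sum_{j\in S_+}\sum_{l\in S_-}\frac{\Real(m_jm_l)}{(j-l)^2}+O(\delta^{-6}).
\]
Passing from $K^+$ to $K^-$ conjugates $m_l$ on $S_-$ and leaves $m_j$ on $S_+$ unchanged. This increases $g^2\Real(m_jm_l)$ by $\nu_j\nu_l/2$. Together with Step 2, the lemma follows.
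\end{proof}

\subsection{The law of large numbers}

We next show that $F_S$ is almost subadditive over scales. Since the mean is already known, this one-sided inequality will be enough for concentration.

\begin{LEMMA}\label{Lsub}
Let $A\subset\{0<|l|<R\}$ and $B\subset\{R\le|l|\le N\}$, where $1\le R\le N$. For all real values of the $V_l$,
\[
\int_I(F_{A\cup B}-F_A-F_B)_+\,\dd E\le C\log n.
\]
\end{LEMMA}

\begin{proof}
For non-negative functions of $E$, write $x\prec x'$ if $x\le\Theta x'$ with $\int_I\log_+\Theta\,\dd E\le C\log n$. This relation is stable under a bounded number of sums and products. We must show that $|\psi_{A\cup B}|\prec|\psi_A\psi_B|$. Recall that $|\psi_A|,|\psi_B|\ge1$.

Write $H_{A\cup B}=(H_A\oplus H_B)+W$. By Lemma \ref{Lrank}(i), the block $W_{BA}$ factors as $YZ^*$, where $Y$ and $Z$ do not depend on $E$ and $\|Y\|_2,\|Z\|_2\le Cn^{1/2}$. Note that
\[
\|e_A\|,\ \|\one_A\|_2\le CR^{1/2},\qquad\|h_B\|,\ \|X_B^{-1}\|_2\le CR^{-1/2}.
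\]
Hence Lemma \ref{Lweak} gives $\|Z^*a_A\|\prec R^{1/2}$ and $\|Y^*u_B\|\prec R^{-1/2}$. Combining Lemma \ref{Lweak} with \eqref{shift} and \eqref{norm}, we also get
\begin{align*}
\|Z^*Xu_A\|&\le g|\psi_A|\bigl(\|Z^*K_A^{-1}e_A\|+\|Z^*K_A^{-1}\|_2\bigr)\prec R^{1/2}|\psi_A|,\\
\|Y^*X^{-1}a_B\|&\le|\psi_B|\bigl(\|Y^*K_B^{-1}X^{-1}e_B\|+\|Y^*K_B^{-1}X^{-1}\|_2\bigr)\prec R^{-1/2}|\psi_B|.
\end{align*}
The off-diagonal blocks of \eqref{mom} yield
\[
W_{BA}u_A=\sigma_Ah_B+X^{-1}YZ^*Xu_A,\qquad W_{AB}a_B=\bar\sigma_Be_A+XZY^*X^{-1}a_B .
\]
Put $u^0=u_A\oplus u_B$ and $a^0=a_A\oplus a_B$. It follows that $Wu^0=\mathcal Uc$ and $Wa^0=\mathcal Vc'$, where
\[
\mathcal U=(R^{1/2}h_B,\ RX^{-1}Y,\ Z),\qquad\mathcal V=(R^{-1/2}e_A,\ R^{-1}XZ,\ Y),
\]
and the coefficient vectors satisfy $\|c\|\prec R^{-1/2}|\psi_A|$ and $\|c'\|\prec R^{1/2}|\psi_B|$. The matrices $\mathcal U$ and $\mathcal V$ do not depend on $E$, and their Hilbert--Schmidt norms are $O(n^{1/2})$.

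Two applications of the resolvent identity give
\[
\sigma_{A\cup B}=\sigma_A+\sigma_B-\ip{a^0}{Wu^0}+\ip{c'}{\mathcal V^*K_{A\cup B}^{-1}\,\mathcal Uc}.
\]
By Lemma \ref{Lweak}, the modulus of the last term is $\prec|\psi_A\psi_B|$. The same holds for
\[
\ip{a^0}{Wu^0}=\sigma_A\sigma_B+\ip{Y^*X^{-1}a_B}{Z^*Xu_A}+\ip{Z^*a_A}{Y^*u_B},
\]
by the four estimates above.
\end{proof}

From now on we fix $\delta=n^{-1/20}$.

\begin{PROPOSITION}\label{PLLN}
Let $S=\{-L_-,\dots,L_+\}\setminus\{0\}$ with $0\le L_\pm\le N$. Then
\[
\bE\int_I|F_S-\cM(S)|\,\dd E\le Cn^{39/40}.
\]
\end{PROPOSITION}

\begin{proof}
Put $R_i=\exp(i\sqrt n)$ and $S_i=\{l\in S:R_i\le|l|<R_{i+1}\}$ for $0\le i\le\sqrt n$. We collect four estimates in the norm of $L^1(\dd E\times\dd\mathbb P)$.

By Lemma \ref{Lsub}, the positive part of $F_S-\sum_iF_{S_i}$ is $O(\sqrt n\log n)$. For fixed $E$ the $F_{S_i}$ are independent, and $\int_IF_{S_i}^2\,\dd E\le Cn$ by \eqref{crude}. So $\sum_i(F_{S_i}-\bE F_{S_i})$ is $O(n^{3/4})$. By Lemmas \ref{Lcauchy} and \ref{Lmean}, $\sum_i(\bE F_{S_i}-\cM(S_i))$ is $O(n^{39/40})$. Finally, $\sum_i\cM(S_i)-\cM(S)=O(\sqrt n)$, because the $\nu_l$ are bounded and the pairs in \eqref{M} separated by a given radius contribute $O(1)$.

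Hence the positive part of $F_S-\cM(S)$ is $O(n^{39/40})$. By Lemmas \ref{Lcauchy} and \ref{Lmean} for $S$ itself, its expectation obeys the same bound. So does its negative part, therefore.
\end{proof}

Define $D_N(E)=n^{-1}\cM(\{0<|l|\le N\})$. For almost every $E$ we have $\nu_l\to\nu(E)$ as $|l|\to\infty$, uniformly in $\delta$. Moreover $\sum_{j,l=1}^N(j+l)^{-2}=n+O(1)$. So the functions $D_N$ are uniformly bounded, and
\begin{equation}\label{DN}
D_N\longrightarrow2\nu-\nu^2=D\qquad\text{almost everywhere.}
\end{equation}
If $N/n\le L_\pm\le N$, then $\cM(S)=nD_N+O(\log n)$, and thus
\begin{equation}\label{LLN}
\bE\int_I|F_S-nD_N|\,\dd E\le Cn^{39/40}.
\end{equation}
If instead $S=\{1,\dots,N\}$, the proposition shows that $F_S/n\to\nu$. Comparison with \eqref{crude} gives $\nu\le1$ almost everywhere, as stated in \eqref{D}.

\section{Fractal dimension of the $A$-type model}\label{S4}

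\subsection{Eigenvectors of the finite matrices}

\begin{THEOREM}\label{T1}
Assume \eqref{hyp} and let $g>0$. Let $\lambda_k$ and $\varphi_k$ be the eigenvalues and normalized eigenvectors of the Lax matrix $H_{\{1,\dots,N\}}$. For every bounded interval $I$,
\[
\lim_{N\to\infty}\frac1N\,\bE\sum_{k:\,\lambda_k\in I}\ \sum_{j=1}^N|\varphi_k(j)|^2\,\Bigl|\frac{\log|\varphi_k(j)|^{-2}}{\log N}-D(\lambda_k)\Bigr|=0,
\]
where $D(E)=1-(1-2\pi g\rho(E))^2$.
\end{THEOREM}

\begin{proof}
By \eqref{avg}, the site $j$ contributes at most $CN^{-1}\bE\int_I|F_S/n-D|\,\dd E$, where $L_-=j-1$ and $L_+=N-j$. If both lengths are at least $N/n$, the integral tends to zero uniformly in $j$, by \eqref{LLN} and \eqref{DN}. The remaining sites form a fraction $O(1/n)$, and for them the integral is bounded by \eqref{crude}.
\end{proof}

So a typical eigenvector at energy $E$ has almost all of its mass on $N^{D(E)+o(1)}$ sites, each of weight $N^{-D(E)+o(1)}$. Its Shannon entropy is $(D(E)+o(1))\log N$.

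Where $0<\nu<1$, the eigenvectors are multifractal and not merely fractal. Indeed, with probability tending to one, at least half of the $|V_j|$ are bounded by a constant. Then \eqref{lower} gives $\sum_j|\varphi_k(j)|^{2q}\ge cN^{1-2q}$ for $0<q<1/2$ and all $\lambda_k\in I$. The R\'enyi dimension of order $q$ is therefore at least $(1-2q)/(1-q)$, which exceeds $D(E)$ for small $q$.

\subsection{Spectral measures of the infinite matrix}

For $\Imag z>0$ put $G(z)=(H-z)^{-1}$. Then
\begin{equation}\label{v}
G_{00}(z)=\frac1{V_0-v(z)},\qquad v(z)=z+\ip h{(H_{\bZ\setminus\{0\}}-z)^{-1}h},
\end{equation}
and $v$ does not depend on $V_0$. The function
\[
U(E,\eta)=\log\frac{\Imag v(E+\ri\eta)}\eta=\log\bigl(1+\|(H_{\bZ\setminus\{0\}}-E-\ri\eta)^{-1}h\|^2\bigr)
\]
is non-increasing in $\eta$. Let $Pf$ denote the Poisson extension of $f$ to the upper half-plane. Then $0<Pf\le\|f\|_\infty$ and $\bE_{V_0}\Imag G_{00}=\pi Pf(v)$.

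\begin{LEMMA}\label{Linf}
Let $\eta=n^4/N$ and $\varepsilon>0$. For large $N$,
\[
\bE\int_IPf(v(E+\ri\eta))\,\mathbb 1\{|U(E,\eta)-nD_N(E)|>\varepsilon n\}\,\dd E\le C\varepsilon^{-1}n^{-1/40}.
\]
\end{LEMMA}

\begin{proof}
Let $G'$ be the resolvent of $H_{\{1,\dots,N\}}$ at $E+\ri\eta$. Lemma \ref{Lrank}(ii) gives $\sum_{j=1}^N|G_{jj}-G'_{jj}|\le CN/n^2$. So $\bE\int_I|G_{jj}-G'_{jj}|\,\dd E\le Cn^{-2}$ for some $j\in[N/4,3N/4]$. Translate this site to $0$. Let $S$ be the set of the other sites of the box, and let $\tilde v$ and $\tilde U$ be the analogues of $v$ and $U$ for the box.

If $|v-\tilde v|\ge\frac12\Imag v$, then for real $t$
\[
\Bigl|\frac1{t-v}-\frac1{t-\tilde v}\Bigr|\ge\frac{|v-\tilde v|}{|t-v|\,(|t-v|+|v-\tilde v|)}\ge\frac{\Imag v}{3|t-v|^2}.
\]
Otherwise $|U-\tilde U|\le\log2$. Averaging over $t=V_0$, we obtain
\[
\bE\int_IPf(v)\,\mathbb 1\{|U-\tilde U|>\log2\}\,\dd E\le Cn^{-2}.
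\]
Let $r(E)$ be the distance from $E$ to the spectrum of $H_S$. The spectral theorem and \eqref{norm} give $0\le F_S-\tilde U\le\log(1+\eta^2/r^2)$. The set $\{r<t\}$ has measure at most $2Nt$, so the integral of this bound over $I$ is $O(\log n)$. Now apply \eqref{LLN} and Markov's inequality.
\end{proof}

\begin{THEOREM}\label{T2}
Assume \eqref{hyp} and let $g>0$. Let $\mu$ be the spectral measure of $H$ at any site. Almost surely,
\[
\lim_{\eta\downarrow0}\frac{\log\mu([E-\eta,E+\eta])}{\log\eta}=1-\bigl(1-2\pi g\rho(E)\bigr)^2\qquad\text{for $\mu$-almost every }E.
\]
Consequently $H$ almost surely has no eigenvalues, and its spectrum is purely singular continuous on the set $\{\nu<1\}$. In particular, the whole spectrum is purely singular continuous if $2\pi g\|f\|_\infty<1$, and also for Cauchy disorder of any width.
\end{THEOREM}

\begin{proof}
It suffices to consider the site $0$. Apply Lemma \ref{Linf} along $N_i=\lceil\exp(i^{80})\rceil$. The bounds are summable, and $\log N_{i+1}/\log N_i\to1$. We use the Borel--Cantelli lemma, \eqref{DN} and the monotonicity of $U$. They show that, almost surely,
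\begin{equation}\label{Imv}
\Imag v(E+\ri\eta)=\eta^{1-D(E)+o(1)}\qquad(\eta\downarrow0)
\end{equation}
for Lebesgue-almost every $E$ at which $\lim_{\eta\downarrow0}Pf(v(E+\ri\eta))>0$. This limit is the density of the absolutely continuous measure $\bE_{V_0}\mu$, and the exceptional set does not depend on $V_0$. Hence almost surely \eqref{Imv} holds for $\mu$-almost every $E$.

We claim that, for $\mu$-almost every $E$,
\begin{equation}\label{ImG}
\Imag G_{00}(E+\ri\eta)=\eta^{D(E)-1+o(1)}.
\end{equation}
For the absolutely continuous part of $\mu$, both $\Imag G_{00}$ and $\Imag v$ have finite positive limits almost everywhere. There $D(E)=1$ by \eqref{Imv}, and \eqref{ImG} holds.

For the singular part, $\Imag G_{00}\to\infty$ almost everywhere, so $v(E+\ri\eta)\to V_0$. If $D(E)=1$, then \eqref{ImG} follows from $\Imag G_{00}\le1/\Imag v$. If $D(E)<1$, we use the bound $|v'(z)|\le\Imag v(z)/\Imag z$, which gives
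\[
\Imag v(E+\ri\eta)\le|v(E+\ri\eta)-V_0|\le\int_0^\eta\Imag v(E+\ri t)\,\frac{\dd t}t=\eta^{1-D(E)+o(1)}.
\]
Since $\Imag G_{00}=\Imag v/|v-V_0|^2$, this proves \eqref{ImG}.

Write $\mu_r=\mu([E-r,E+r])$. By \eqref{ImG}, $\mu_\eta\le2\eta\Imag G_{00}\le\eta^{D+o(1)}$. Summing this bound over dyadic shells, the part of $\mu$ at distance greater than $r=\eta^{1-\varepsilon}$ from $E$ contributes at most $\eta\,r^{D-2+o(1)}$ to $\Imag G_{00}(E+\ri\eta)$. This is negligible compared with \eqref{ImG}. The rest contributes at most $\mu_r/\eta$, so $\mu_r\ge\eta^{D+o(1)}$. Letting $\varepsilon\to0$ proves the formula.

Finally, $\bE\mu$ has density $\rho$, so almost surely $0<\nu\le1$ holds $\mu$-almost everywhere. A positive local dimension excludes atoms, and a local dimension less than one excludes an absolutely continuous part.
\end{proof}

\section{The $BC_N$-type model}\label{S5}

In the rational case the $BC_N$ Calogero--Moser system has two independent couplings, $g$ and $g_1\in\mathbb R$. Its Lax matrix \cite{OP} at the positions $1,\dots,N$ is indexed by $j,l\in\{\pm1,\dots,\pm N\}$ and has the entries
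\[
\cH_{jj}=\sgn(j)V_{|j|},\qquad\cH_{j,-j}=\frac{\ri g_1}{2j},\qquad\cH_{jl}=\frac{\ri g}{j-l}\quad(l\ne\pm j).
\]
Each momentum now occurs twice, with opposite signs, so \eqref{avg} is not available. We therefore work with the local density of states
\[
\varrho_j(E)=\Imag(\cH-E-\ri\eta)^{-1}_{jj},\qquad\eta=n^4/N.
\]
The number $\eta\varrho_j(E)$ measures the weight at $j$ of the eigenvectors within about $n^4$ level spacings from $E$.

\begin{THEOREM}\label{T3}
Assume \eqref{hyp}. For all $g>0$, $g_1\in\mathbb R$ and $\varepsilon>0$, and every bounded interval $I$,
\[
\lim_{N\to\infty}\frac1N\sum_{j=1}^N\bE\int_I\varrho_j(E)\,\mathbb 1\Bigl\{\Bigl|\frac{\log(\eta\varrho_j(E))}{\log N}+D(E)\Bigr|>\varepsilon\Bigr\}\,\dd E=0.
\]
\end{THEOREM}

\begin{proof}
We first prove the statement with $\Imag G_{jj}(E+\ri\eta)$ in place of $\varrho_j$. By \eqref{v}, under the measure $\Imag G_{00}\,\dd E\,\dd\mathbb P$ the set $\{|V_0-v|>n\Imag v\}$ has mass $O(1/n)$. Off this set, $n^{-2}\le\Imag G_{00}\cdot\Imag v\le1$. So the statement follows from Lemma \ref{Linf} and \eqref{DN}.

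Let $B=\{N/n\le j\le N\}$. The sites $0<j<N/n$ contribute $O(1/n)$ and may be ignored. Let $\cH^0$ be obtained from $\cH$ by replacing $g_1$ with $g$ in the entries $(j,-j)$ with $|j|\in B$. Let $\cG$ and $\cG^0$ be the resolvents of $\cH$ and $\cH^0$ at $E+\ri\eta$. We have $\|\cH-\cH^0\|\le Cn/N$ and $\int\|\cG\|_2^2\,\dd E=\int\|\cG^0\|_2^2\,\dd E=2\pi N/\eta$. Hence
\[
\int_I\|\cG-\cG^0\|_1\,\dd E\le CN/n^3.
\]
Lemma \ref{Lrank}(ii) applies to the block $B$ in both $\cH^0$ and $H$, and this block is the same in the two operators. Therefore
\[
\frac1N\int_I\sum_{j\in B}|\cG_{jj}-G_{jj}|\,\dd E\le Cn^{-2}.
\]
Thus the measures weighted by $\varrho_j$ and by $\Imag G_{jj}$ differ by $O(n^{-2})$ in total variation. Outside a set of mass $O(n^{-2})$, the two weights agree up to a factor $2$. The theorem follows.
\end{proof}

\section{Discussion}\label{S6}

Integrability entered the proof only through the rank-one constraint \eqref{mom} and the Cauchy form of the entries that it forces. It turned a norm into a ratio of determinants, kept the numerator away from zero, and made the interaction of the two halves quadratic in the Green function. No exact averaging property of the disorder was needed, which is why \eqref{D} holds for all laws satisfying \eqref{hyp}. The formula has the shape predicted in \cite{BG1} for the Ruijsenaars--Schneider ensemble, with the coupling replaced by the local filling $\nu(E)$. At the end of the chain the interaction term is absent, and Proposition \ref{PLLN} gives the boundary exponent $\nu(E)$ in place of $D(E)$.

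Several questions are not settled here. We have determined the information dimension, but not the R\'enyi dimensions of other orders. We have not computed the level compressibility, for which Theorem \ref{T1} and the conjecture of \cite{BG1} predict the value $(1-\nu(E))^2$. We do not know whether $\nu<1$ almost everywhere for every admissible $f$ at large $g$. The uniform law corresponds to $\alpha=1$ in \eqref{hyp} and just escapes our argument.

Finally, the relativistic ensembles remain to be treated by this method. The Lax matrices of the rational $C_n$ and $BC_n$ RSvD systems in \cite{Pusztai} are also of Cauchy type and also come from a rank-one moment map constraint. It is natural to ask whether their eigenvectors obey \eqref{D}, and how the additional couplings affect the exponents at the boundary.

\begin{thebibliography}{99}

\bibitem{BGS1} E.~Bogomolny, O.~Giraud, C.~Schmit, Random matrix ensembles associated with Lax matrices, Phys. Rev. Lett. 103 (2009) 054103.

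\bibitem{BGS2} E.~Bogomolny, O.~Giraud, C.~Schmit, Integrable random matrix ensembles, Nonlinearity 24 (2011) 3179--3213.

\bibitem{FG} Y.V.~Fyodorov, O.~Giraud, High values of disorder-generated multifractals and logarithmically correlated processes, arXiv:1407.4035.

\bibitem{Pusztai} B.G.~Pusztai, On the classical $r$-matrix structure of the rational $BC_n$ Ruijsenaars--Schneider--van Diejen system, arXiv:1508.03556.

\bibitem{Levitov} L.S.~Levitov, Delocalization of vibrational modes caused by electric dipole interaction, Phys. Rev. Lett. 64 (1990) 547--550.

\bibitem{EM} F.~Evers, A.D.~Mirlin, Anderson transitions, Rev. Mod. Phys. 80 (2008) 1355--1417.

\bibitem{BG2} E.~Bogomolny, O.~Giraud, Perturbation approach to multifractal dimensions for certain critical random matrix ensembles, arXiv:1106.5898.

\bibitem{BG3} E.~Bogomolny, O.~Giraud, Multifractal dimensions for all moments for certain critical random matrix ensembles in the strong multifractality regime, arXiv:1112.2164.

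\bibitem{BG1} E.~Bogomolny, O.~Giraud, Eigenfunction entropy and spectral compressibility for critical random matrix ensembles, Phys. Rev. Lett. 106 (2011) 044101.

\bibitem{Jiricek} S.~Jiricek, M.~Hopjan, V.~Kravtsov, B.~Altshuler, L.~Vidmar, Universal relation between spectral and wavefunction properties at criticality, arXiv:2506.11675.

\bibitem{AM} M.~Aizenman, S.~Molchanov, Localization at large disorder and at extreme energies: an elementary derivation, Commun. Math. Phys. 157 (1993) 245--278.

\bibitem{FYY} J.~Fan, F.~Yang, J.~Yin, Localization lengths of power-law random band matrices, arXiv:2604.12248.

\bibitem{KLS} A.~Kiselev, Y.~Last, B.~Simon, Modified Pr\"ufer and EFGP transforms and the spectral analysis of one-dimensional Schr\"odinger operators, Commun. Math. Phys. 194 (1998) 1--45.

\bibitem{KU} J.P.~Keating, H.~Uebersch\"ar, Multifractal scaling of quantum eigenfunctions in the thermodynamic limit, arXiv:2611.08087.

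\bibitem{Moser} J.~Moser, Three integrable Hamiltonian systems connected with isospectral deformations, Adv. Math. 16 (1975) 197--220.

\bibitem{Lloyd} P.~Lloyd, Exactly solvable model of electronic states in a three-dimensional disordered Hamiltonian: non-existence of localized states, J. Phys. C 2 (1969) 1717--1725.

\bibitem{KKS} D.~Kazhdan, B.~Kostant, S.~Sternberg, Hamiltonian group actions and dynamical systems of Calogero type, Commun. Pure Appl. Math. 31 (1978) 481--507.

\bibitem{SK} K.~Sawada, T.~Kotera, Integrability and a solution for the one-dimensional $N$-particle system with inversely quadratic pair potentials, J. Phys. Soc. Japan 39 (1975) 1614--1618.

\bibitem{Wilson} G.~Wilson, Collisions of Calogero--Moser particles and an adelic Grassmannian, Invent. Math. 133 (1998) 1--41.

\bibitem{SW} B.~Simon, T.~Wolff, Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians, Commun. Pure Appl. Math. 39 (1986) 75--90.

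\bibitem{AENSS} M.~Aizenman, A.~Elgart, S.~Naboko, J.H.~Schenker, G.~Stolz, Moment analysis for localization in random Schr\"odinger operators, Invent. Math. 163 (2006) 343--413.

\bibitem{Shepp} L.A.~Shepp, Distinguishing a sequence of random variables from a translate of itself, Ann. Math. Statist. 36 (1965) 1107--1112.

\bibitem{OP} M.A.~Olshanetsky, A.M.~Perelomov, Classical integrable finite-dimensional systems related to Lie algebras, Phys. Rep. 71 (1981) 313--400.

\end{thebibliography}

\end{document}
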